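\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage}
\usepackage[round]{natbib}

\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\mincut}{min-cut}
\DeclareMathOperator{\Sch}{Sch}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calE}{{\cal E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{question}{Question}

\title{Hypergraph Vertex Sparsifiers, Coverage Functions and\\ Extension of Diversities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every graph with $k$ terminals can be replaced by a graph on the terminals alone that preserves all minimum terminal cuts within a factor of $O(\sqrt{\log k})$. We prove that nothing of this kind holds for hypergraphs. We construct unweighted hypergraphs for which every hypergraph on the terminals has quality $\Omega(k^{1/350})$. If the sparsifier may use $z$ additional vertices, its quality is still $\Omega((k/(z+1))^{1/350})$. Hence the optimal quality of hypergraph vertex sparsifiers is $k^{\Theta(1)}$. We also show that hypergraph Laplacians do not have approximate Schur complements of subpolynomial quality.

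These bounds follow from a separation of two basic classes of submodular functions: the rank function of a transversal matroid can be polynomially far from every coverage function. Finally, we show that the optimal quality of hypergraph sparsifiers equals the Lipschitz extendability constant of $\ell_1$ diversities. This constant is therefore polynomial in $k$, while its counterpart for $\ell_1$ metrics is $O(\sqrt{\log k})$.
\end{abstract}

\section{Introduction}

We consider the following question: can the non-terminal vertices of a hypergraph be eliminated without much change to the minimum cuts between its terminals? Let $G$ be a weighted hypergraph with a set $K$ of $k$ terminals. A hypergraph $H$ is a \emph{$Q$-quality cut sparsifier} for $G$ if, for every bipartition of $K$, the cheapest cuts that induce it in $G$ and in $H$ have the same cost up to a factor of $Q$. Ideally, $K$ is the whole vertex set of $H$. For example, suppose that $G$ is the netlist of one module of a circuit and $K$ is the set of its pins. If we substitute $H$ for the module, then the cost of the best partition of the circuit consistent with any given partition of the remaining vertices and the pins changes by a factor of at most $Q$, however large the module was.

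For graphs, the question is well understood. \citet{Moitra} proved that sparsifiers of quality $O(\log k/\log\log k)$ on the terminals always exist. \citet{CLLM}, \citet{EGK} and \citet{MM} showed how to find them in polynomial time. Makarychev and Makarychev also identified the optimal quality with the Lipschitz extendability constant $e_k(\ell_1,\ell_1)$, and gave a lower bound of $\Omega(\sqrt{\log k}/\log\log k)$ based on a theorem of \citet{FJS}. Recently, \citet{Naor} obtained an almost matching upper bound of $O(\sqrt{\log k})$ by combining this characterization and the work of \citet{CNR} with a solution of Ball's extension problem.

Much of the theory of sparsification carries over to hypergraphs. The number of \emph{hyperedges} can be made nearly linear while preserving cuts \citep{CKN} or the Laplacian energy \citep{KKTY}. The number of \emph{vertices} can be bounded in terms of $k$ and the size of the cuts that have to be preserved \citep{KW,JHSZ,ESW}, but these constructions retain non-terminal vertices. If only terminals may be kept, a Gomory--Hu tree gives quality $k-1$ \citep{DDSSS}. Trees are known to be poor approximators of hypergraph cuts \citep{RSS}. To our knowledge, however, no super-constant lower bound was known when $H$ may be an arbitrary hypergraph on $K$, and it was open whether Moitra's theorem extends to hypergraphs.

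We answer this question in the negative. We construct an unweighted hypergraph with at most $k$ non-terminal vertices and at most $k$ hyperedges such that every sparsifier with $z$ non-terminal vertices has quality
$$\Omega\Bigl(\Bigl(\frac{k}{z+1}\Bigr)^{1/350}\Bigr)$$
(Theorem~\ref{thm:main}). So the best quality on the terminals is $k^{\Theta(1)}$, and a sparsifier of quality $k^{o(1)}$ needs $k^{1-o(1)}$ non-terminal vertices. We do not determine the optimal exponent. The same hypergraph shows that the Schur complement of a hypergraph Laplacian cannot be approximated by a hypergraph Laplacian within a factor of $o(k^{1/350})$ (Theorem~\ref{thm:schur}). For graphs, the Schur complement is exactly a graph Laplacian.

The main step is a result on set functions. Given a bipartite graph with $N$ left vertices, let $f(T)$ be the size of the largest matching whose left endpoints lie in $T$. We show that $f$ can be at multiplicative distance $\Omega(N^{1/350})$ from every coverage function (Theorem~\ref{thm:coverage}). \citet{DDSSS}, who studied approximation of one class of submodular functions by another, proved a lower bound of $e/(e-1)$ for uniform matroids; we know of no larger previous bound for matching functions. For \emph{general} submodular functions, lower bounds of $\Omega(N^{1/3}/\log^2N)$ are known against coverage functions \citep{DDSSS} and against hypergraph cut functions \citep{BCCX}. They rest on the matroids of \citet{BH}, which have no short approximate descriptions. This reason does not apply to $f$, which is specified by $N^2$ bits. The result closest to ours is the polynomial lower bound of \citet{AHKL} for oblivious assignment of clients to servers. The throughput of an oblivious assignment is a coverage function whose sets are contained in neighborhoods of servers. Our bound holds for coverage functions with arbitrary sets.

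In the last part of the paper (Section~\ref{sec:diversities}), we interpret the lower bound geometrically. We prove that the optimal quality of hypergraph sparsifiers equals the extendability constant for Lipschitz maps between $\ell_1$ diversities in the sense of \citet{BT}. The proof adapts the duality argument that \citet{MM} gave for graphs.

\medskip

\textbf{Overview of the Proof.}
We exhibit a linear inequality that holds for all coverage functions and that a matching function violates by a polynomial factor. Our ground set is the cube $\{0,1\}^n$. Pick a random point $u$, and let $T$ consist of $t$ random points at distance $r$ from $u$. Let $S$ be the ball of radius $r$ around $u$, let $S'$ be a slightly smaller ball, and let $x$ be a random point. We show that for a number $\theta=2^{-\Omega(n)}$, every coverage function $g$ satisfies
\begin{equation}\label{eq:overview}
\Exp\, g(T)\leq \Exp\, g(S')+\theta\,\Exp\, g(S)+\theta t\,\Exp\, g(\{x\}).
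\end{equation}
By linearity, we only have to bound the probability that $T$ meets a fixed set $A$. If $S'$ meets $A$, the first term pays for this event. Otherwise, every path of length $r$ from $u$ to $A$ is almost a shortest path to $A$. The bound of \citet{Varopoulos} and \citet{Carne} shows that such paths are rare, whatever the shape of $A$, and the other two terms pay for them.

In our bipartite graph, the neighborhood of each right vertex is a Hamming ball.\footnote{Graphs defined by balls in high-dimensional spaces were used by \citet{AMS} to construct dense graphs that split into large induced matchings.} We choose the parameters so that $S$ has $O(t)$ neighbors on average. Most of them are at the very limit of its reach, so $S'$ has only $O(\theta t)$ neighbors. On the other hand, the $t$ points of $T$ already suffice to match $\Omega(t)$ of them. Thus for the matching function, the left side of (\ref{eq:overview}) is $\Omega(t)$ and the right side is $O(\theta t)$. It remains to observe that matching functions are terminal cut functions of hypergraphs, and that a hypergraph on the terminals can approximate a monotone function only if a coverage function can.

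\begin{definition}[Hypergraph cut sparsifier]
A weighted hypergraph $G=(V,w)$ is a finite set $V$ with a weight $w_e\geq0$ for every nonempty $e\subset V$. The sets of positive weight are its hyperedges. For $W\subset V$, a set of terminals $K\subset V$, and $T\subset K$, let
$$\cut_G(W)=\sum_{e:\ e\cap W\neq\varnothing,\ e\setminus W\neq\varnothing}w_e,
\qquad
\mincut_G(T)=\min_{W\subset V:\ W\cap K=T}\cut_G(W).$$
A weighted hypergraph $H=(V',w')$ with $K\subset V'$ is a $Q$-quality cut sparsifier for $G$ if for all $T\subset K$,
$$\mincut_G(T)\leq\mincut_H(T)\leq Q\cdot\mincut_G(T).$$
The vertices in $V'\setminus K$ are called Steiner vertices.
\end{definition}

\section{Preliminaries}
We collect here the definitions and the standard facts that we use.

\subsection{Hypergraph Cuts}
The cut function of a hypergraph is symmetric and submodular. Consequently, for all sets of vertices $W$ and $W'$,
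\begin{align}
\cut(W\cap W')+\cut(W\cup W')&\leq\cut(W)+\cut(W'),\label{eq:submod}\\
\cut(W\setminus W')+\cut(W'\setminus W)&\leq\cut(W)+\cut(W').\label{eq:posimod}
\end{align}
We write $Q_k^{hyp}$ for the infimum of all $Q$ such that every weighted hypergraph with at most $k$ terminals has a $Q$-quality cut sparsifier without Steiner vertices.

The function $\mincut_G$ is itself symmetric and submodular, and vanishes on the empty set. Every such function on $k$ elements is approximated within a factor of $k-1$ by the cut function of a weighted tree on these elements \citep{DDSSS}. Hence $Q_k^{hyp}\leq k-1$ for $k\geq2$.

\subsection{Coverage Functions and Matchings}
\begin{definition}[Coverage function]
A function $g$ on the subsets of a finite set $X$ is a coverage function if there are weights $c_A\geq0$, $A\subset X$, such that
$$g(T)=\sum_{A:\ A\cap T\neq\varnothing}c_A\qquad\text{for all }T\subset X.$$
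\end{definition}

\begin{definition}[Matching function]
Consider a bipartite graph with left side $X$. Its matching function $f$ assigns to $T\subset X$ the largest size of a matching whose left endpoints lie in $T$.
\end{definition}

Matching functions are exactly the rank functions of transversal matroids. They are also special cases of assignment (OXS) valuations. A matching function is monotone, and $f(\{x\})\leq1$ for every $x$. Denote the set of neighbors of $U\subset X$ by $\Gamma(U)$. By K\H{o}nig's theorem \citep[see][]{Schrijver},
\begin{equation}\label{eq:konig}
f(T)=\min_{U\subset T}\bigl(|T\setminus U|+|\Gamma(U)|\bigr).
\end{equation}

\subsection{Random Walks}
We denote the Hamming distance on $\{0,1\}^n$ by $d$, and the closed ball of radius $h$ around $u$ by $B(u,h)$. A step of the random walk on the cube flips a uniformly random coordinate. We need the following form of the Varopoulos--Carne bound. Its short proof is reproduced in Appendix~\ref{sec:carne}.

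\begin{theorem}[\citet{Varopoulos}, \citet{Carne}]\label{thm:VC}
Let $A,A'\subset\{0,1\}^n$ be sets of densities $\alpha$ and $\beta$ such that $d(a,a')>h$ for all $a\in A$ and $a'\in A'$. Let $Z_0,Z_1,\dots$ be the random walk started at a uniformly random point, and let $\Sigma_r$ be a sum of $r$ independent uniform signs. Then
$$\Pr(Z_0\in A',\ Z_r\in A)\leq\Pr(|\Sigma_r|>h)\,\sqrt{\alpha\beta}.$$
\end{theorem}

\section{Matching Functions and Coverage Functions}\label{sec:coverage}
The goal of this section is the following theorem. We prove inequality (\ref{eq:overview}) in Section~\ref{subsec:ineq}, and construct a matching function that violates it in Section~\ref{subsec:graph}.

\begin{theorem}\label{thm:coverage}
Let $\ell\geq1$ be an integer and $N=2^{400\ell}$. There is a bipartite graph with $N$ left vertices and at most $N$ right vertices whose matching function $f$ has the following property. If $g$ is a coverage function and $f(T)\leq g(T)\leq Q f(T)$ for all $T$, then
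$$Q\geq\frac{(9/4)^\ell}{210}\geq\frac{N^{1/350}}{210}.$$
\end{theorem}

Throughout the section, we use the parameters
$$n=400\ell,\qquad r=40\ell,\qquad \rho=120\ell,\qquad R=\rho+r=160\ell,\qquad\theta=(4/9)^\ell,$$
and
$$\pi=\binom Rr\Big/\binom nr,\qquad t=\lfloor1/\pi\rfloor.$$
The number $\pi$ has a simple meaning. Suppose that $d(u,y)=R$, and let $x$ be a random point at distance $r$ from $u$. Then $d(x,y)\leq\rho$ if and only if all $r$ flipped coordinates are among the $R$ coordinates where $u$ and $y$ differ. This happens with probability $\pi$.

Let $X=\{0,1\}^n$, and let $u\in X$ be uniformly random. Given $u$, choose $x_1,\dots,x_t$ independently and uniformly among the points at distance exactly $r$ from $u$. Define random sets
$$T=\{x_1,\dots,x_t\},\qquad S=B(u,r),\qquad S'=B(u,r-2\ell).$$

\subsection{An Inequality for Coverage Functions}\label{subsec:ineq}
We start with a numerical estimate. Let
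$$q=\prod_{i=0}^{r-1}\Bigl(1-\frac in\Bigr),\qquad \varepsilon=\Pr(|\Sigma_r|>r-2\ell).$$
Note that $q$ is the probability that $r$ steps of the random walk flip $r$ distinct coordinates.

\begin{lemma}\label{lem:numbers}
We have $\varepsilon\sqrt t/q\leq2\theta$.
\end{lemma}
\begin{proof}
If $|\Sigma_r|>r-2\ell$, then one of the two signs occurs fewer than $\ell$ times. Hence,
$$\varepsilon\leq2\cdot2^{-r}\sum_{j<\ell}\binom rj\leq2\cdot2^{-r}\Bigl(\frac{er}{\ell}\Bigr)^{\ell}=2\cdot2^{-r}(40e)^\ell\leq2\cdot2^{-r}e^{4.69\ell}.$$
Let $p=\prod_{i=\rho+1}^R(i/n)$. Then $\pi=p/q$, so $t\leq q/p$ and
$$\frac{\varepsilon\sqrt t}{q}\leq\frac{\varepsilon}{\sqrt{pq}}\leq\frac{2e^{4.69\ell}}{\sqrt{4^rp\,q}}.$$
Since the logarithm is increasing,
$$\ln(4^rp)=\sum_{i=\rho+1}^R\ln\frac{4i}{n}\geq n\int_{0.3}^{0.4}\ln(4s)\,ds=(160\ln1.6-120\ln1.2-40)\,\ell\geq13.32\,\ell.$$
Using $\ln(1-i/n)\geq-i/(n-i)$, we also get
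$$\ln q\geq-\frac{r^2}{2(n-r)}=-\frac{20}{9}\,\ell\geq-2.23\,\ell.$$
Therefore, $\varepsilon\sqrt t/q\leq2e^{(4.69-5.545)\ell}=2e^{-0.855\ell}$. The lemma follows, since $\ln(9/4)<0.82$.
\end{proof}

\begin{lemma}\label{lem:ineq}
Every coverage function $g$ on $X$ satisfies
$$\Exp\, g(T)\leq\Exp\, g(S')+\theta\,\Exp\, g(S)+\theta t\cdot2^{-n}\sum_{x\in X}g(\{x\}).$$
\end{lemma}
\begin{proof}
Both sides are linear in $g$. So it is enough to show that for every nonempty $A\subset X$ of density $\alpha$,
\begin{equation}\label{eq:hit}
\Pr(T\cap A\neq\varnothing)\leq\Pr(S'\cap A\neq\varnothing)+\theta\Pr(S\cap A\neq\varnothing)+\theta t\alpha.
\end{equation}
Let $A'=\{v\in X:\ r-2\ell<d(v,A)\leq r\}$, and let $\beta$ be the density of $A'$. Then $\beta\leq\Pr(S\cap A\neq\varnothing)$. If $T$ meets $A$, then $d(u,A)\leq r$, and so either $S'$ meets $A$ or $u\in A'$. By the union bound,
$$\Pr(T\cap A\neq\varnothing)\leq\Pr(S'\cap A\neq\varnothing)+t\Pr(u\in A',\ x_1\in A).$$

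Consider the random walk $Z_0,\dots,Z_r$ started at a uniformly random point. With probability $q$, it flips $r$ distinct coordinates. Conditioned on this event, the pair $(Z_0,Z_r)$ has the same distribution as $(u,x_1)$. Hence, by Theorem~\ref{thm:VC} with $h=r-2\ell$,
$$\Pr(u\in A',\ x_1\in A)\leq\frac1q\Pr(Z_0\in A',\ Z_r\in A)\leq\frac\varepsilon q\sqrt{\alpha\beta}.$$
Now we apply Lemma~\ref{lem:numbers} and the inequality between the geometric and arithmetic means:
$$t\Pr(u\in A',\ x_1\in A)\leq\frac{\varepsilon\sqrt t}{q}\sqrt{t\alpha\cdot\beta}\leq2\theta\sqrt{t\alpha\cdot\beta}\leq\theta(t\alpha+\beta).$$
This proves (\ref{eq:hit}).
\end{proof}

\subsection{The Bipartite Graph}\label{subsec:graph}
Let $\sigma=2^{-n}\binom nR$ and $m=\lfloor t/\sigma\rfloor$. Since $\binom nR\binom Rr=\binom nr\binom{n-r}{\rho}$, we have
$$1\leq m\leq\frac1{\pi\sigma}=2^n\Big/\binom{n-r}{\rho}\leq2^n.$$
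Given points $y_1,\dots,y_m\in X$, we define a bipartite graph with left side $X$ and right side $\{1,\dots,m\}$. We join $x$ to $j$ if $d(x,y_j)\leq\rho$. Let $f$ be the matching function of this graph. We first bound $f$ on the balls $S$ and $S'$.

\begin{lemma}\label{lem:balls}
For every choice of $y_1,\dots,y_m$, we have $\Exp f(S)\leq3t$ and $\Exp f(S')\leq3\theta t$.
\end{lemma}
\begin{proof}
For $1\leq i\leq R$,
$$\binom n{i-1}\Big/\binom ni=\frac{i}{n-i+1}\leq\frac{R}{n-R}=\frac23.$$
Summing a geometric series, we get $\Pr(d(u,y_j)\leq R-h)\leq3\sigma(2/3)^h$ for every $j$ and every integer $0\leq h\leq r$. If $j$ has a neighbor in $B(u,r-h)$, then $d(u,y_j)\leq R-h$ by the triangle inequality. Therefore,
$$\Exp f(B(u,r-h))\leq\Exp\,|\Gamma(B(u,r-h))|\leq3m\sigma(2/3)^h\leq3t(2/3)^h.$$
We apply this with $h=0$ and $h=2\ell$.
\end{proof}

Next, we show that $T$ has a large matching.

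\begin{lemma}\label{lem:matching}
There are points $y_1,\dots,y_m$ for which $\Exp f(T)\geq t/30$.
\end{lemma}
\begin{proof}
Choose $y_1,\dots,y_m$ uniformly at random, independently of each other and of $u,x_1,\dots,x_t$. Call a pair $(i,j)$ \emph{good} if $d(u,y_j)=R$ and $d(x_i,y_j)\leq\rho$. Call a good pair $(i,j)$ \emph{isolated} if no other good pair has the form $(i',j)$ or $(i,j')$.

Each isolated pair $(i,j)$ gives an edge between $x_i$ and $j$, and these edges form a matching. Indeed, distinct isolated pairs have distinct indices $i$ and distinct indices $j$. They also have distinct points $x_i$: if $x_{i'}=x_i$ for some $i'\neq i$, then $(i',j)$ is good whenever $(i,j)$ is.

We compute the probability that $(i,j)$ is isolated. The pair is good with probability $\sigma\pi$. By the symmetry of the cube, this remains true conditionally on any values of $u$ and $x_i$. Now fix $u$, $x_i$ and $y_j$ for which $(i,j)$ is good. Each pair $(i',j)$ with $i'\neq i$ is good with probability $\pi$, and this event depends only on $x_{i'}$. Each pair $(i,j')$ with $j'\neq j$ is good with probability $\sigma\pi$, and this event depends only on $y_{j'}$. Thus all these events are independent, and
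$$\Pr\bigl((i,j)\text{ is isolated}\bigr)=\sigma\pi(1-\pi)^{t-1}(1-\sigma\pi)^{m-1}\geq\frac{\sigma\pi}{e^2}.$$
Here we used that $t\pi\leq1$, that $m\sigma\pi\leq1$, and that $(1-1/s)^{s-1}\geq1/e$ for integers $s\geq1$.

Since $m\sigma\geq t/2$ and $t\pi\geq1/2$, the expected number of isolated pairs is at least
$$\frac{t\cdot m\sigma\pi}{e^2}\geq\frac{t}{4e^2}\geq\frac t{30}.$$
Hence $\Exp f(T)\geq t/30$ for some fixed choice of $y_1,\dots,y_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coverage}]
Take the graph from Lemma~\ref{lem:matching}. Let $g$ be a coverage function with $f\leq g\leq Qf$. By Lemmas~\ref{lem:matching}, \ref{lem:ineq} and \ref{lem:balls},
$$\frac t{30}\leq\Exp\, g(T)\leq Q\Bigl(\Exp f(S')+\theta\,\Exp f(S)+\theta t\Bigr)\leq7Q\theta t.$$
Therefore, $Q\geq1/(210\,\theta)$. Finally, $(9/4)^7>2^8$, and so $1/\theta\geq2^{8\ell/7}=N^{1/350}$.
\end{proof}

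\section{Lower Bounds for Sparsifiers}\label{sec:sparsifiers}
We now derive our main result from Theorem~\ref{thm:coverage}. We treat cut sparsifiers in Section~\ref{subsec:cuts} and Schur complements in Section~\ref{subsec:schur}.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that the following holds for all integers $k\geq2$ and $z\geq0$. There exists an unweighted hypergraph $G$ with $k$ terminals, at most $k$ other vertices and at most $k$ hyperedges, such that every cut sparsifier for $G$ with at most $z$ Steiner vertices has quality at least
$$c\,\Bigl(\frac k{z+1}\Bigr)^{1/350}.$$
In particular, $c\,k^{1/350}\leq Q_k^{hyp}\leq k-1$.
\end{theorem}

\subsection{Cut Sparsifiers}\label{subsec:cuts}
Consider the bipartite graph from Theorem~\ref{thm:coverage}, with left side $X$, right side $\{1,\dots,m\}$ and matching function $f$. We define an unweighted hypergraph $G_\ell$. Its terminals are the points of $X$, which we call \emph{sources}, and $m$ \emph{sinks} $s_1,\dots,s_m$. It has one non-terminal vertex $v_x$ for each $x\in X$. Its hyperedges are
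$$\{x,v_x\}\quad\text{for }x\in X,\qquad\text{and}\qquad e_j=\{s_j\}\cup\{v_x:\ x\text{ is adjacent to }j\}\quad\text{for }1\leq j\leq m.$$
Thus $G_\ell$ has $N+m\leq2N$ terminals, $N$ other vertices and $N+m$ hyperedges.

\begin{lemma}\label{lem:mincut}
For every $T\subset X$, we have $\mincut_{G_\ell}(T)=f(T)$.
\end{lemma}
\begin{proof}
A set of vertices whose terminals are exactly $T$ has the form $W=T\cup\{v_x:x\in U\}$ for some $U\subset X$. It contains no sinks, so it cuts $e_j$ if and only if $j\in\Gamma(U)$. Hence,
$$\cut_{G_\ell}(W)=|T\setminus U|+|U\setminus T|+|\Gamma(U)|.$$
Replacing $U$ with $U\cap T$ does not increase this expression. The claim now follows from (\ref{eq:konig}).
\end{proof}

Cut functions are not monotone, so they are not coverage functions. The next lemma shows that this does not help them to approximate a monotone function.

\begin{lemma}\label{lem:tocoverage}
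Let $H=(V',w')$ be a weighted hypergraph, let $X\subset V'$, and let $f$ be a monotone function on the subsets of $X$. Suppose that $f(T)\leq\cut_H(T)\leq Qf(T)$ for all $T\subset X$. Then there is a coverage function $g$ on $X$ with $f\leq g\leq2Qf$.
\end{lemma}
\begin{proof}
Let $g(T)$ be the total weight of the hyperedges that have at least two vertices and meet $T$. This is a coverage function, and $g(T)\geq\cut_H(T)\geq f(T)$.

Let $T'$ be a uniformly random subset of $T$. Consider a hyperedge $e$ counted in $g(T)$, and choose $a\in e\cap T$ and $b\in e\setminus\{a\}$. Whether or not $b$ belongs to $T'$, the set $T'$ separates $a$ from $b$ with conditional probability $1/2$. Therefore,
$$g(T)\leq2\,\Exp\cut_H(T')\leq2Q\,\Exp f(T')\leq2Qf(T).\qedhere$$
\end{proof}

To deal with Steiner vertices, we use a standard uncrossing argument.

\begin{lemma}\label{lem:uncross}
Let $H$ be a weighted hypergraph with terminal set $K$ and at most $z$ other vertices. Let $X_1,\dots,X_{z+1}$ be disjoint subsets of $K$. Then for some $i$, we have $\mincut_H(T)=\cut_H(T)$ for all $T\subset X_i$.
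\end{lemma}
\begin{proof}
For each $i$, let $W_i$ be an inclusion-minimal set with $W_i\cap K=X_i$ and $\cut_H(W_i)=\mincut_H(X_i)$. Let $i\neq j$. The terminals in $W_i\setminus W_j$ and $W_j\setminus W_i$ are exactly $X_i$ and $X_j$, respectively. By (\ref{eq:posimod}), both sets are minimum cuts. By minimality, $W_i\cap W_j=\varnothing$. So the $z+1$ sets $W_i$ are pairwise disjoint, and one of them contains only terminals. For this index, $\cut_H(X_i)=\mincut_H(X_i)$.

Now let $T\subset X_i$, and let $W$ be any set with $W\cap K=T$. Then $W\cap X_i=T$. The terminals in $W\cup X_i$ are exactly $X_i$, so $\cut_H(W\cup X_i)\geq\cut_H(X_i)$. Applying (\ref{eq:submod}) to $W$ and $X_i$, we get $\cut_H(T)\leq\cut_H(W)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $k/(z+1)<2^{401}$, we let $G$ consist of a single edge between two of the terminals. Every sparsifier for $G$ has quality at least $1$, which suffices if $c$ is small enough.

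Otherwise, let $\ell$ be the largest integer such that $N=2^{400\ell}$ satisfies $2N(z+1)\leq k$. Then $\ell\geq1$ and $N>2^{-401}k/(z+1)$. Let $G$ be the disjoint union of $z+1$ copies of $G_\ell$, together with enough isolated terminals to make the number of terminals equal to $k$. Denote the set of sources of the $i$-th copy by $X_i$. By Lemma~\ref{lem:mincut}, the restriction of $\mincut_G$ to the subsets of $X_i$ is a copy of $f$.

Let $H$ be a $Q$-quality cut sparsifier for $G$ with at most $z$ Steiner vertices. By Lemma~\ref{lem:uncross}, there is an index $i$ such that
$$f(T)\leq\cut_H(T)\leq Qf(T)\qquad\text{for all }T\subset X_i.$$
By Lemma~\ref{lem:tocoverage}, some coverage function approximates $f$ within a factor of $2Q$. By Theorem~\ref{thm:coverage}, $Q\geq N^{1/350}/420$.
\end{proof}

\begin{remark}
The theorem can be restated for graphs with capacities on nodes. Replace each hyperedge with a node of unit capacity adjacent to its vertices, and give the vertices infinite capacity. Hypergraphs on $K$ correspond to networks in which every edge joins a terminal to a capacitated node. Thus such networks need quality $\Omega(k^{1/350})$ to represent the terminal vertex cuts of general networks, no matter how many capacitated nodes they use.
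\end{remark}

\begin{remark}
Large hyperedges are essential. Replacing a hyperedge $e$ with a clique whose edges have weight $w_e/(|e|-1)$ changes its contribution to each cut by a factor between $1$ and $|e|/2$. Hence, by the theorem of \citet{Naor}, hypergraphs of rank $\Delta$ have sparsifiers on the terminals of quality $O(\Delta\sqrt{\log k})$. Since $G_\ell$ has rank at most $N+1$, a polynomial dependence on $\Delta$ cannot be avoided.
\end{remark}

\subsection{Schur Complements}\label{subsec:schur}
The Laplacian energy of a function $h:V\to\bbR$ on a hypergraph $G=(V,w)$ is
$$\calE_G(h)=\sum_ew_e\max_{a,b\in e}\,(h(a)-h(b))^2.$$
The Schur complement of $G$ onto $K$ assigns to a function $h:K\to\bbR$ the least energy of its extensions to $V$. We denote this value by $\Sch_G(h)$. If $G$ is a graph, then $\Sch_G=\calE_H$ for a weighted graph $H$ on $K$.

\begin{theorem}\label{thm:schur}
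For every $k\geq2$, there is an unweighted hypergraph $G$ with a set $K$ of $k$ terminals that has the following property. If $H$ is a weighted hypergraph on $K$ and $\Sch_G\leq\calE_H\leq Q\cdot\Sch_G$, then $Q=\Omega(k^{1/350})$.
\end{theorem}
\begin{proof}
We may assume that $k\geq2^{401}$. Let $G$ be the hypergraph from the proof of Theorem~\ref{thm:main} for $z=0$. We claim that for every set of sources $T$,
$$f(T)/2\leq\Sch_G(\one_T)\leq f(T).$$
For the upper bound, extend $\one_T$ by the indicator function of a minimum cut and use Lemma~\ref{lem:mincut}. For the lower bound, consider an extension $h$ of $\one_T$ and a matching of size $f(T)$ with left endpoints in $T$. If $x$ is matched to $j$, then $h(x)=1$ and $h(s_j)=0$. So the hyperedges $\{x,v_x\}$ and $e_j$ together contribute at least $(1-h(v_x))^2+h(v_x)^2\geq1/2$ to the energy. Different edges of the matching give different hyperedges, and the claim follows.

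Since $\calE_H(\one_T)=\cut_H(T)$, we get $f(T)\leq2\cut_H(T)\leq2Qf(T)$. We double the weights in $H$ and apply Lemma~\ref{lem:tocoverage} and Theorem~\ref{thm:coverage}. This gives $Q\geq N^{1/350}/840$, where $N>2^{-401}k$.
\end{proof}

\section{Extension of Diversities}\label{sec:diversities}
A diversity assigns a size to every finite set of points, in the same way as a metric assigns a size to every pair. In this section, we express $Q_k^{hyp}$ as an extendability constant for diversities, and conclude that this constant is polynomial in $k$.

\begin{definition}[$\ell_1$ diversity, \citet{BT}]
The $\ell_1$ diversity of a finite nonempty set $A\subset\bbR^d$ is
$$\delta(A)=\sum_{i=1}^d\max_{a,b\in A}|a_i-b_i|.$$
\end{definition}

We say that a map $\varphi$ from a finite set $K\subset\bbR^d$ to $\bbR^{d'}$ is $C$-Lipschitz if $\delta(\varphi(A))\leq C\delta(A)$ for every nonempty $A\subset K$. Let $e_k^{div}$ be the infimum of all $C$ with the following property: for all $d$ and $d'$, and all finite sets $K\subset V\subset\bbR^d$ with $|K|\leq k$, every $1$-Lipschitz map $K\to\bbR^{d'}$ has a $C$-Lipschitz extension to $V$. If we consider only two-point sets $A$ in this definition, we get the constant $e_k(\ell_1,\ell_1)$, which is $O(\sqrt{\log k})$ by the results of \citet{MM} and \citet{Naor}.

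\begin{theorem}\label{thm:duality}
For every $k\geq2$, we have $Q_k^{hyp}=e_k^{div}$.
\end{theorem}

The proof follows that of the identity for graphs in \citet{MM}. For a hypergraph $G=(V,w)$ with terminal set $K$, and for maps $\psi:V\to\bbR^d$ and $\varphi:K\to\bbR^d$, let
$$\|\psi\|_G=\sum_ew_e\,\delta(\psi(e)),\qquad
\Lambda_G(\varphi)=\sum_{i=1}^d\int_{-\infty}^{\infty}\mincut_G(\{a\in K:\varphi_i(a)>\tau\})\,d\tau.$$
Note that
\begin{equation}\label{eq:coarea}
\|\psi\|_G=\sum_{i=1}^d\int_{-\infty}^{\infty}\cut_G(\{v\in V:\psi_i(v)>\tau\})\,d\tau.
\end{equation}

\begin{lemma}\label{lem:minext}
The minimum of $\|\psi\|_G$ over all extensions $\psi$ of $\varphi$ equals $\Lambda_G(\varphi)$. It is attained by an extension with values in the smallest axis-parallel box that contains $\varphi(K)$.
\end{lemma}
\begin{proof}
By (\ref{eq:coarea}), every extension satisfies $\|\psi\|_G\geq\Lambda_G(\varphi)$. Conversely, write each coordinate as $\varphi_i=b+\sum_j\lambda_j\one_{T_j}$, where $b=\min\varphi_i$, the sets $T_j$ are the nonempty proper superlevel sets of $\varphi_i$, and $\lambda_j>0$ are the gaps between its consecutive values. Let $W_j$ be a minimum cut for $T_j$, and put $\psi_i=b+\sum_j\lambda_j\one_{W_j}$. Then $\psi_i$ extends $\varphi_i$ and takes values between $\min\varphi_i$ and $\max\varphi_i$. By the triangle inequality, $\|\psi_i\|_G\leq\sum_j\lambda_j\mincut_G(T_j)$. We sum over $i$.
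\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:duality}]
First, let $Q>Q_k^{hyp}$. Consider finite sets $K\subset V\subset\bbR^d$ with $|K|\leq k$ and a $1$-Lipschitz map $\varphi:K\to\bbR^{d'}$. Let $w$ be a probability distribution on the nonempty subsets of $V$. Let $G=(V,w)$, and let $H$ be a $Q$-quality cut sparsifier for $G$ on $K$. Denote the identity maps on $K$ and $V$ by $I_K$ and $I_V$. We have
$$\Lambda_G(\varphi)\leq\|\varphi\|_H\leq\|I_K\|_H\leq Q\Lambda_G(I_K)\leq Q\|I_V\|_G.$$
The first and third inequalities follow from (\ref{eq:coarea}) and the definition of a sparsifier. The second holds because $\varphi$ is $1$-Lipschitz, and the fourth follows from Lemma~\ref{lem:minext}.

Let $\Psi$ be the compact convex set of extensions of $\varphi$ with values in the box from Lemma~\ref{lem:minext}. We have shown that for every $w$, some $\psi\in\Psi$ satisfies
$$\sum_ew_e\bigl(\delta(\psi(e))-Q\delta(e)\bigr)\leq0.$$
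The left side is continuous and convex in $\psi$, and linear in $w$. By the minimax theorem \citep{Sion}, one map $\psi\in\Psi$ satisfies the inequality for all $w$. This map is $Q$-Lipschitz. Hence $e_k^{div}\leq Q_k^{hyp}$.

Now let $Q>e_k^{div}$, and suppose that a hypergraph $G=(V,w)$ with at most $k$ terminals has no $Q$-quality cut sparsifier on its terminal set $K$. Let $\chi_T(A)=1$ if $T$ cuts $A$, and $\chi_T(A)=0$ otherwise. Then the system
$$\mincut_G(T)\leq\sum_{A\subset K}w'_A\,\chi_T(A)\leq Q\cdot\mincut_G(T)\qquad(T\subset K)$$
has no nonnegative solution $w'$. By the Farkas lemma, there are nonnegative weights $\mu_T$ and $\nu_T$ such that
\begin{align}
\sum_T\mu_T\,\chi_T(A)&\leq\sum_T\nu_T\,\chi_T(A)\qquad\text{for all }A\subset K,\label{eq:dom}\\
\sum_T\mu_T\mincut_G(T)&>Q\sum_T\nu_T\mincut_G(T).\label{eq:gap}
\end{align}
For each $T\subset K$, let $W_T$ be a minimum cut for $T$. Define maps $\varphi$ on $K$ and $\psi$ on $V$, with one coordinate for each $T$, by
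$$\varphi_T(a)=\mu_T\one_T(a),\qquad\psi_T(v)=\nu_T\one_{W_T}(v).$$
Inequality (\ref{eq:dom}) says that $\delta(\varphi(A))\leq\delta(\psi(A))$ for all nonempty $A\subset K$. So $\psi(a)\mapsto\varphi(a)$ is a well-defined $1$-Lipschitz map on $\psi(K)$. Let $\Phi$ be a $Q$-Lipschitz extension of it to $\psi(V)$. Then $\Phi\circ\psi$ extends $\varphi$, and by Lemma~\ref{lem:minext},
$$\sum_T\mu_T\mincut_G(T)=\Lambda_G(\varphi)\leq\|\Phi\circ\psi\|_G\leq Q\|\psi\|_G=Q\sum_T\nu_T\mincut_G(T).$$
This contradicts (\ref{eq:gap}). Hence $Q_k^{hyp}\leq e_k^{div}$.
\end{proof}

\begin{corollary}
We have $\Omega(k^{1/350})\leq e_k^{div}\leq k-1$.
\end{corollary}

Two quantitative questions remain.

\begin{question}
What is the correct exponent of $k$ in $Q_k^{hyp}$?
\end{question}

\begin{question}
Does every weighted hypergraph have a cut sparsifier of polylogarithmic quality with polynomially many Steiner vertices? By Theorem~\ref{thm:main}, at least $k/(\log k)^{O(1)}$ of them are needed.
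\end{question}

\appendix
\section{The Varopoulos--Carne Bound}\label{sec:carne}
For the reader's convenience, we recall the argument of \citet{Carne}.

\begin{proof}[Proof of Theorem~\ref{thm:VC}]
Let $P$ be the transition matrix of the walk. It is symmetric, and its eigenvalues lie in $[-1,1]$. Let $C_j$ be the Chebyshev polynomial of degree $j$, defined by $C_j(\cos\phi)=\cos j\phi$. Since $|C_j|\leq1$ on $[-1,1]$, the operator norm of $C_j(P)$ is at most $1$. From the identity
$$\cos^r\phi=\Exp\, e^{i\Sigma_r\phi}=\Exp\cos(|\Sigma_r|\phi),$$
we get $P^r=\Exp\, C_{|\Sigma_r|}(P)$.

The $(a,a')$ entry of $C_j(P)$ is zero if $d(a,a')>j$. Therefore, $\langle\one_{A'},C_j(P)\one_A\rangle=0$ for $j\leq h$. For $j>h$, this inner product is at most $\sqrt{|A||A'|}$. Hence,
$$\Pr(Z_0\in A',\ Z_r\in A)=2^{-n}\langle\one_{A'},P^r\one_A\rangle\leq\Pr(|\Sigma_r|>h)\sqrt{\alpha\beta}.\qedhere$$
\end{proof}

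\end{document}
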